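\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Tm}{Theorem}[section]
\newtheorem{La}[Tm]{Lemma}
\newtheorem{Pn}[Tm]{Proposition}
\newtheorem{Dn}[Tm]{Definition}
\newtheorem{Rk}[Tm]{Remark}
\newtheorem{Ee}[Tm]{Example}
\def\BR{{\mathbb R}}\def\BC{{\mathbb C}}\def\BZ{{\mathbb Z}}
\def\BT{{\mathbb T}}\def\BS{{\mathbb S}}
\def\cB{{\cal B}}\def\cC{{\cal C}}\def\cE{{\cal E}}\def\cI{{\cal I}}
\def\cK{{\cal K}}\def\cL{{\cal L}}\def\cT{{\cal T}}\def\cY{{\cal Y}}
\def\bP{{\bf P}}\def\ve{\varepsilon}
\def\tr{{\rm tr}\,}\def\Tr{{\rm Tr}\,}\def\dist{{\rm dist}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}}

\title{The continuous Heisenberg magnet as the hydrodynamic limit of
classical and quantum Heisenberg chains at nonzero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The isotropic Heisenberg magnet on a ring of $N$ sites is started from a
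Gibbs state whose magnetization slowly changes direction. It is proved that
at times of order $N^2$ the magnetization solves the continuous Heisenberg
(Landau--Lifshitz) equation, up to a translation along the ring. The
coefficient in the equation is found explicitly; at infinite temperature it
is the reciprocal of the magnetization. The same is proved for the quantum
spin $1/2$ chain, as long as an associated space curve has no
self-intersections. No noise is added and no ergodic hypothesis is made. The
monodromy matrix of the underlying canonical system takes the place of such
a hypothesis.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $\sigma=(\sigma^1,\sigma^2,\sigma^3)$ be the Pauli matrices. Our starting
point is the pair of linear systems
\begin{equation}\label{sys}
\frac{dY}{dx}=z\,(m(x)\cdot\sigma)Y,\qquad
W_{n+1}-W_n=-\frac{i}{\lambda}\,(S_n\cdot\sigma)W_n ,
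\end{equation}
where $m(x)$ and $S_n$ lie on the unit sphere $\BS^2\subset\BR^3$. The first
is a gauge form of the skew selfadjoint canonical (Zakharov--Shabat) system.
The second is its discrete analog, for which Kaashoek and Sakhnovich
\cite{KS} solved the direct and inverse problems with rational Weyl
functions. The discrete system is the auxiliary system of the isotropic
Heisenberg magnet (IHM) model \cite{Skl,FT}
\begin{equation}\label{IHM}
\frac{dS_n}{dt}=j_n-j_{n-1},\qquad
j_n=\frac{2\,S_n\times S_{n+1}}{1+S_n\cdot S_{n+1}},
\end{equation}
and the continuous one plays the same role for the Landau--Lifshitz equation
\begin{equation}\label{LL}
u_t=D\,u\times u_{xx},\qquad |u|=1 .
\end{equation}
When neighbouring spins are nearly parallel, (\ref{LL}) with $D=1$ is the
long wave limit of (\ref{IHM}). At nonzero temperature neighbouring spins are
not nearly parallel, and only averages over many sites can vary slowly. We
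shall prove that these averages still obey (\ref{LL}), with a different
constant $D$, and that the same is true for the quantum Heisenberg chain.

We work on the ring $n\in\BZ/N\BZ$ and put $\BT=\BR/\BZ$. Fix an inverse
temperature $\beta\ge0$, a field strength $h>0$ and a smooth map
$u_0:\BT\to\BS^2$. Equation (\ref{IHM}) is Hamiltonian and conserves
$\sum\log(1+S_n\cdot S_{n+1})$. So its solutions are global, and it preserves
the measure
\[
d\mu_N=\prod_n k(S_n,S_{n+1})\,dS_n,\qquad
k(S,S')=\Big(\frac{1+S\cdot S'}{2}\Big)^{\beta},
\]
where $dS$ is normalized area. We draw the initial data from the \emph{local
Gibbs measure}
\begin{equation}\label{nu}
d\nu_N={\rm const}\cdot\exp\Big(h\sum_n u_0(n/N)\cdot S_n\Big)\,d\mu_N .
\end{equation}
The field $h$ serves only to prepare the state and does not enter the
dynamics.

The constant $D$ is expressed through equilibrium averages. For $e\in\BS^2$
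let $\rho_e$ denote the expectation for two neighbouring spins $S,S'$ in the
infinite volume Gibbs state that corresponds to $u_0\equiv e$. Introduce the
bounded $3\times3$ matrix function
\begin{equation}\label{Theta}
\Theta=\frac1{12}(S'-S)\otimes(S'-S)
+\frac{5+S\cdot S'}{12(1+S\cdot S')}\,(S+S')\otimes(S+S'),
\end{equation}
and put
\begin{equation}\label{D}
\ell=\rho_{e_3}(S^3),\qquad w=\rho_{e_3}(\Theta_{33}-\Theta_{11}),\qquad
D=\frac{w}{\ell^3}.
\end{equation}
The magnetization $\ell$ is positive. From now on $\tau>0$ is fixed, and $u$
is the smooth solution of (\ref{LL}) on $[0,\tau]\times\BT$ with this $D$ and
with $u(0,\cdot)=u_0$. Such a solution exists for every $\tau$; see
\cite{ZGT}.

\begin{Tm}\label{T1}
Let $S_n(t)$ solve $(\ref{IHM})$ with initial distribution $\nu_N$. For every
$\ve>0$ there is $c>0$ such that, for large $N$, the following holds with
probability at least $1-e^{-cN}$. For each $t\in[0,\tau]$ there is
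$\theta\in\BT$ such that
\begin{equation}\label{main}
\max_{1\le l\le N}\Big|\frac1N\sum_{n=1}^{l}S_n(N^2t)
-\ell\int_0^{l/N}u(t,x+\theta)\,dx\Big|\le\ve .
\end{equation}
Given finitely many continuous functions $\chi$ on $\BS^2\times\BS^2$, one
may also require $(\ref{main})$ with $S_n$ replaced by $\chi(S_n,S_{n+1})$
and $\ell u$ replaced by $\rho_u(\chi)$.
\end{Tm}

Next we turn to the quantum chain. Now $S_n$ is the vector of Pauli matrices
acting on the $n$-th factor of $(\BC^2)^{\otimes N}$, the number $\beta$ is
an arbitrary real number, and
\[
H=-\frac12\sum_nS_n\cdot S_{n+1},\qquad
R_N={\rm const}\cdot\exp\Big(-\beta H+h\sum_nu_0(n/N)\cdot S_n\Big),
\]
with $\Tr R_N=1$. We write $\langle O\rangle_t=\Tr(R_Ne^{itH}Oe^{-itH})$. The
states $\rho_e$ are defined as before, and $\ell$, $w$, $D$ are given by
(\ref{D}) with
\begin{equation}\label{Thetaq}
\Theta_{ab}=S^aS'^{\,b}.
\end{equation}
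We call $u(t,\cdot)$ \emph{simple} if the space curve
$x\mapsto\int_0^xu(t,x')\,dx'$ has no self-intersections. Here $x$ runs over
$\BT$ if the curve is closed and over $\BR$ otherwise. For instance, a map
with values in an open hemisphere is simple.

\begin{Tm}\label{T2}
Assume that $u(t,\cdot)$ is simple for $0\le t\le\tau$. Let $f$ be a
continuous function on $\BT^p$ that is invariant under simultaneous
translation of its arguments. Then for $t\in[0,\tau]$ and all indices
$a_1,\dots,a_p$ we have
\begin{multline}\label{mainq}
\lim_{N\to\infty}\frac1{N^p}\sum_{n_1,\dots,n_p}
f\Big(\frac{n_1}N,\dots,\frac{n_p}N\Big)
\big\langle S^{a_1}_{n_1}\cdots S^{a_p}_{n_p}\big\rangle_{N^2t}\\
=\ell^{\,p}\int_{\BT^p}f(x)\,u^{a_1}(t,x_1)\cdots u^{a_p}(t,x_p)\,dx .
\end{multline}
\end{Tm}

A product of two observables of this kind is again of this kind, so
(\ref{mainq}) is a law of large numbers. At infinite temperature the
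coefficient takes a simple form.

\begin{Pn}\label{P3}
Let $\beta=0$. Then $D=1/\ell$ for both chains. Here $\ell=\coth h-1/h$ for
the classical chain and $\ell=\tanh h$ for the quantum chain.
\end{Pn}

Thus a spin wave precesses faster when the chain is less polarized. Replacing
$S_n\times S_{n+1}$ by a product of averages in the quantum equations of
motion would give the opposite prediction, $D=\ell$.

Both theorems describe the profile up to a translation, and we do not
determine this translation. It is governed by the spin current along the
local magnetization, which is expected to be ballistic. In the initial state
only the direction of the magnetization varies. Variations of $\beta$ and $h$
are expected to move on the shorter time scale $N$ and are not treated here.

The limit (\ref{LL}) has been studied for slowly varying classical spins
\cite{SSB}, and the classical dynamics has been obtained from quantum spins
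of large size \cite{FKL}. For thermal states the usual obstacle is to show
that local equilibrium persists. In the derivation of the Euler equations
this is achieved by adding noise \cite{OVY}, or by assuming ergodicity in the
quantum case \cite{NY}. For integrable systems there are limit theorems on
the time scale $N$, for instance for hard rods \cite{BDS} and for the Toda
lattice \cite{AN}. The Gibbs measures of (\ref{IHM}) are studied in
\cite{AKV}. Bulchandani \cite{Bu} proposed that slow rotations of the
magnetization in isotropic chains are hydrodynamic modes governed by a
Landau--Lifshitz equation; see also \cite{DGIV}. This picture is used to
explain the superdiffusion observed in \cite{DKSD,LZP}. Theorems \ref{T1} and
\ref{T2} establish the equation for any fixed $\ell>0$. We know of no earlier
proof, and of no earlier occurrence of formula (\ref{D}).

The proofs regard the spins as the edges of a long polygon. The trace of the
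monodromy matrix of (\ref{sys}) is conserved, and this prevents the
macroscopic curve traced by the polygon from getting shorter. Conservation of
entropy prevents it from getting longer, and in the case of equality it
forces local equilibrium. An exact identity for the circulation of a vector
field along the polygon then closes the equation. The remaining uniqueness
argument uses the comparison vector field of Jerrard and Smets
\cite{JS1,JS2} for the binormal flow; Lemma \ref{Lcal} is a version of their
estimate. They also observed that rapidly oscillating curves can converge to
a binormal flow with a changed speed. Limit states for the quantum chain are
constructed as in mean field theory \cite{RW}, and Lemma \ref{Lcomm} extends
a classical commutator identity of Sutherland \cite{Su}.

There are four further sections. Section 1 collects the facts about Gibbs
states that we need. Section 2 contains the two deterministic ingredients
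common to both chains. Theorem \ref{T1} is proved in Section 3. In Section 4
we prove Theorem \ref{T2} and Proposition \ref{P3}, and give an example.

\section{Preliminaries from statistical mechanics}

We treat the two chains together. Let $\cB$ be the real Banach space of
observables of two neighbouring spins $S,S'$. It consists of the continuous
functions on $\BS^2\times\BS^2$ in the classical case, and of the Hermitian
operators on $\BC^2\otimes\BC^2$ in the quantum case. A \emph{test function}
is a continuous map $\phi:\BT\to\cB$. A \emph{macrostate} is a measurable
family $\pi=(\pi_x)_{x\in\BT}$ of states on $\cB$, that is, of probability
measures or density matrices. We put
\[
\pi(\phi)=\int_\BT\pi_x(\phi(x))\,dx,\qquad m_\pi(x)=\pi_x(S).
\]
In the weak topology defined by test functions the macrostates form a compact
metrizable space $\cY$. We fix a metric on it. For a measurable map
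$\xi:\BT\to\BS^2$ we denote by $\rho_\xi$ the macrostate
$x\mapsto\rho_{\xi(x)}$.

A classical configuration defines a macrostate $\pi^N$, which is the unit
mass at $(S_n,S_{n+1})$ for $(n-1)/N<x\le n/N$. In the quantum case
$\pi^N(\phi)$ denotes the operator $N^{-1}\sum_n\phi(n/N)_{n,n+1}$, whose
$n$-th term acts on the sites $n$ and $n+1$. The \emph{partition function} is
\[
Z_N(\phi)=\int e^{N\pi^N(\phi)}d\mu_N,\qquad\mbox{respectively}\qquad
Z_N(\phi)=\Tr e^{N\pi^N(\phi)}.
\]

For constant $\phi$ the \emph{pressure} $P(\phi)=\lim N^{-1}\log Z_N(\phi)$
exists. It is convex, Lipschitz with constant one, and real analytic on every
line in $\cB$. Its derivative at $\phi$ is the two-spin expectation in the
corresponding infinite volume Gibbs state. In the quantum case these facts
are contained in \cite{Ar}. In the classical case $e^{P(\phi)}$ is the
largest eigenvalue of the integral operator with kernel $ke^{\phi}$. The
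square of this operator has a continuous positive kernel, so the
Perron--Frobenius theorem applies. It also shows that the two-spin
distribution has a bounded density, and that for $n\ge2$ the kernel of the
$n$-th power lies between two fixed positive multiples of $e^{nP(\phi)}$.

For every test function we have
\begin{equation}\label{press}
\lim_{N\to\infty}N^{-1}\log Z_N(\phi)=\bP(\phi):=\int_\BT P(\phi(x))\,dx .
\end{equation}
Indeed, replacing $\phi$ by $\phi'$ changes $N^{-1}\log Z_N$ by at most
$\sup\|\phi-\phi'\|$, so it suffices to consider step functions. For these
the ring can be cut at the jumps at the cost of a bounded factor in $Z_N$.

Put $\phi_e=h\,e\cdot S$ in the classical case and
$\phi_e=\frac\beta2S\cdot S'+h\,e\cdot S$ in the quantum case, and let
$\phi_\xi$ be the map $x\mapsto\phi_{\xi(x)}$. Then $\rho_e$ is the
derivative of $P$ at $\phi_e$. By rotation invariance the numbers
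\[
P_0=P(\phi_e),\qquad \cI=\rho_e(\phi_e)-P_0
\]
do not depend on $e$. As a function of $h\in\BR$ the pressure $P_0$ is even,
convex, analytic and unbounded. Hence $\ell=dP_0/dh>0$ for $h>0$. Invariance
under rotations and under the reflection of the chain gives
\begin{equation}\label{sym}
\rho_e(S)=\ell e,\qquad \rho_e(\Theta)=w\,e\otimes e+w'I_3
\end{equation}
with a constant $w'$. Finally, by dominated convergence,
\begin{equation}\label{der}
\frac{d}{d\ve}\bP(\phi_\xi+\ve\chi)\Big|_{\ve=0}=\rho_\xi(\chi)
\end{equation}
for every test function $\chi$.

The density of $\nu_N$ with respect to $\mu_N$ equals
$e^{N\pi^N(\phi_{u_0})}/Z_N(\phi_{u_0})$ up to a bounded factor. So
(\ref{press}), (\ref{der}) and the exponential Chebyshev inequality show that
for every $\ve>0$ there is $c>0$ with
\begin{equation}\label{lln}
\nu_N\big(\dist(\pi^N,\rho_{u_0})>\ve\big)\le e^{-cN}\qquad(N\ \mbox{large}).
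\end{equation}

\section{The monodromy matrix and the binormal flow}

In this section we characterize local equilibrium by conserved quantities and
construct the vector field that will measure the distance to the solution
$u$.

For a bounded measurable $m:\BT\to\BR^3$ let $Y$ solve the first system in
(\ref{sys}) with $Y(0)=I_2$, and put $\Delta(z,m)=\tr Y(1)$. Written as a
series of iterated integrals, $\Delta(z,m_\pi)$ is seen to be continuous in
$\pi\in\cY$.

\begin{La}\label{Llength}
If $\Delta(z,m)=\Delta(z,\ell u_0)$ for $z=1,2,\dots$, then
$\int_\BT|m|\,dx\ge\ell$.
\end{La}
{\bf Proof.} For $z>0$ we have $|\Delta(z,m)|\le2\exp(z\int|m|)$. Hence it
suffices to show that $|\Delta(z,\ell u_0)|\ge e^{\ell z-C}-1$ for large $z$.
Choose a smooth periodic unitary matrix function $V$ with
$V^*(u_0\cdot\sigma)V=\sigma^3$. If $y$ is a vector solution for $m=\ell u_0$,
then $\eta=V^*y$ satisfies $\eta'=(\ell z\sigma^3+E(x))\eta$, where
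$\|E\|\le C$. Therefore
\[
(|\eta_1|^2-|\eta_2|^2)'\ge2(\ell z-C)\,|\eta|^2 .
\]
For $\ell z>C$ the solution with $\eta(0)=(1,0)$ thus satisfies
$|\eta(x)|\ge e^{(\ell z-C)x}$ for all $x>0$. So $Y(1)$ has an eigenvalue of
modulus at least $e^{\ell z-C}$. Since $\det Y(1)=1$, the lemma follows.
$\Box$

\begin{Dn}\label{Dadm}
A macrostate $\pi$ is called admissible if
\begin{align}
\pi(\phi)&\le\cI+\bP(\phi)\quad\mbox{for all test functions }\phi,\label{a}\\
\Delta(z,m_\pi)&=\Delta(z,\ell u_0)\quad\mbox{for }z=1,2,\dots,\label{b}
\end{align}
and if, in the quantum case, also $\pi(S\cdot S')=\rho_e(S\cdot S')$.
\end{Dn}
The admissible macrostates form a compact set $\cK$. It contains
$\rho_{u_0}$, because $P$ is convex.

\begin{Pn}\label{Prig}
Every admissible macrostate has the form $\rho_\xi$ with a measurable
$\xi:\BT\to\BS^2$. Moreover, if a macrostate $\pi$ satisfies $(\ref{a})$ and
$\pi(\phi_{u_0})\ge\cI+P_0$, then $\pi=\rho_{u_0}$.
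\end{Pn}
{\bf Proof.} Let $\pi$ satisfy (\ref{a}), and let $\xi$ be a measurable unit
vector field with
\begin{equation}\label{sat}
\pi(\phi_\xi)\ge\cI+P_0 .
\end{equation}
Approximating $\xi$ almost everywhere by bounded continuous vector functions,
we see that (\ref{a}) holds for $\phi=\phi_\xi+\ve\chi$, where $\chi$ is any
test function. Subtracting (\ref{sat}) we obtain
\[
\ve\,\pi(\chi)\le\bP(\phi_\xi+\ve\chi)-\bP(\phi_\xi)\qquad(\ve\in\BR).
\]
By (\ref{der}) this gives $\pi(\chi)=\rho_\xi(\chi)$, that is,
$\pi=\rho_\xi$. Taking $\xi=u_0$ proves the second statement. If $\pi$ is
admissible, choose $\xi$ so that $m_\pi=|m_\pi|\,\xi$. Lemma \ref{Llength}
yields $\pi(h\,\xi\cdot S)=h\int|m_\pi|\ge h\ell$. Hence
$\pi(\phi_\xi)\ge\rho_e(\phi_e)$, which is (\ref{sat}). $\Box$

\medskip
Put $T(t,s)=u(t,s/\ell)$ and $\kappa=T_s$. In view of (\ref{LL}) and
(\ref{D}) the equations
\begin{equation}\label{bin}
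\Gamma_s=T,\qquad \Gamma_t=\frac w\ell\,T\times\kappa,\qquad\Gamma(0,0)=0
\end{equation}
are compatible. They define a curve $\Gamma(t,\cdot)$ that is parametrized by
arc length and moves by the binormal flow. It satisfies
\[
\Gamma(t,s+\ell)=\Gamma(t,s)+M,\qquad M=\ell\int_\BT u_0\,dx .
\]
To allow for a small error in the period $M$, we introduce a parameter
$b\in\BR^3$ and the \emph{tubular coordinates} $(s,v)$ given by
\begin{equation}\label{tube}
y=\Gamma(t,s)+s\,b+v,\qquad v\perp T(t,s).
\end{equation}
Fix $0<r<1/4$ so small that $(s,v)\mapsto y$ is a local diffeomorphism for
$|v|\le2r$, $|b|\le r$ and $0\le t\le\tau$. The formula
\begin{equation}\label{X}
X(t,y)=(1-|v|^2)\,T(t,s)
\end{equation}
defines a vector field near the curve, which is multivalued where the tube
overlaps itself. Each derivative of $X$ with respect to $t$ and $y$ is a
smooth function of $(t,s,v,b)$ and is $\ell$-periodic in $s$. Let
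$\omega={\rm curl}\,X$. For a $3\times3$ matrix $Q$ we write
$\nabla\omega:Q=\sum Q_{ij}\,\partial_i\omega_j$; note that
$\nabla\omega:I_3=0$. For unit vectors $\xi$ put
\begin{equation}\label{q}
q(\xi)=\partial_tX\cdot\xi-\frac w\ell\,\nabla\omega:(\xi\otimes\xi).
\end{equation}
We shall compare $q$ with the quantity
\begin{equation}\label{def}
1-X\cdot\xi=|v|^2+\tfrac12(1-|v|^2)\,|\xi-T|^2 .
\end{equation}

\begin{La}\label{Lcal}
There is a constant $K$ such that $|q(\xi)|\le K(1-X\cdot\xi+|b|)$ for all
unit vectors $\xi$ and all $|v|\le2r$, $|b|\le r$, $0\le t\le\tau$.
\end{La}
{\bf Proof.} By smoothness in $b$ we may assume that $b=0$. Put $f=1-|v|^2$
and $g=1-\kappa\cdot v$. Then $\nabla s=T/g$ and $\nabla f=-2v$, and the part
of $\nabla g$ normal to $T$ is $-\kappa$. Since $X=fg\nabla s$, we get
\[
\omega=\nabla(fg)\times\nabla s=T\times\Big(2v+\frac fg\,\kappa\Big).
\]
Let $\zeta$ be the part of $\xi$ normal to $T$, and let $O_2$ stand for
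$O(|v|^2+|\xi-T|^2)$. Then $\xi=T+\zeta+O_2$. We have $\omega\cdot T=0$,
$(\zeta\cdot\nabla)T=0$ and $(T\cdot\nabla)T=\kappa/g$. Therefore
\begin{gather*}
T\cdot(\zeta\cdot\nabla)\omega=0,\qquad
T\cdot(T\cdot\nabla)\omega=-\omega\cdot\kappa/g=2v\cdot(T\times\kappa)+O_2,\\
\zeta\cdot(T\cdot\nabla)\omega=\zeta\cdot(T\times\kappa_s)+O_2 .
\end{gather*}
Adding these we obtain
\[
\nabla\omega:(\xi\otimes\xi)=2v\cdot(T\times\kappa)
+\zeta\cdot(T\times\kappa_s)+O_2 .
\]
Now differentiate in $t$ with $y$ fixed. The relation $v\cdot T=0$ gives
$s_t=v\cdot T_t/g=O(|v|)$, and $f_t=2v\cdot\Gamma_t$. Hence
\[
\partial_tX\cdot\xi=\big(f_tT+f(T_t+s_t\kappa)\big)\cdot\xi
=2v\cdot\Gamma_t+\zeta\cdot T_t+O_2 .
\]
By (\ref{bin}) the main terms in (\ref{q}) cancel. So $q=O_2$, and it remains
to use (\ref{def}). $\Box$

\section{The classical magnet}

In this section we prove Theorem \ref{T1}. First we show that local
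equilibrium persists for an exponentially long time. Let $\pi^N(t)$ be the
macrostate of the configuration at time $t$, and let $m^N=m_{\pi^N}$. The
function $m^N$ equals $S_n$ on the $n$-th cell, and so
\[
\Delta(z,m^N)=\cosh^N(z/N)\,\tr\prod_{n=N}^{1}
\big(I_2+\tanh(z/N)\,S_n\cdot\sigma\big).
\]
The product is the monodromy matrix of the discrete system in (\ref{sys}).
By the zero curvature representation of (\ref{IHM}) (see \cite{Skl,FT} or
the introduction of \cite{KS}) its trace is conserved. Thus $\Delta(z,m^N)$
does not depend on time.

\begin{La}\label{Lleq}
For every $\ve>0$ there is $c>0$ such that, for large $N$, with
$\nu_N$-probability at least $1-e^{-cN}$ we have $\dist(\pi^N(t),\cK)\le\ve$
for all $0\le t\le e^{cN}$.
\end{La}
{\bf Proof.} By compactness of $\cY$ there are $\delta>0$, an integer $p$ and
smooth test functions $\phi_1,\dots,\phi_p$ with the following property. If
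\[
G_i(\pi):=\pi(\phi_i)-\cI-\bP(\phi_i)\le4\delta,\qquad
|\Delta(i,m_\pi)-\Delta(i,\ell u_0)|\le\delta
\]
for $i=1,\dots,p$, then $\dist(\pi,\cK)\le\ve$. By (\ref{press}) and
(\ref{lln}), outside an event of exponentially small probability the
conditions on $\Delta$ hold at time zero, hence at all times, and
\begin{equation}\label{dens}
d\nu_N/d\mu_N\le e^{N(\cI+\delta)} .
\end{equation}
It remains to estimate the $\mu_N$-measure of the set of initial data for
which $G=G_i(\pi^N)$ exceeds $4\delta$ before a time $t_0$.

On this set either $G(0)>3\delta$, or the integral of $|dG/dt|$ over the
times $t\le t_0$ with $G>3\delta$ is at least $\delta$. We have
$|dG/dt|\le CN^{-1}\sum|j_n|$, and $\mu_N$ is invariant. So the measure in
question is at most
\begin{equation}\label{rice}
\mu_N(G>3\delta)+\frac{Ct_0}{\delta N}\sum_n\int_{G>3\delta}|j_n|\,d\mu_N .
\end{equation}
If $\alpha$ is the angle between $S_n$ and $S_{n+1}$, then
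$|j_n|=2\tan(\alpha/2)$, which is integrable over $S_n\in\BS^2$. The
conditional density of $S_n$ under $\mu_N$, given the other spins, is
bounded. Changing $S_n$ alone changes $G$ by $O(1/N)$. Hence for large $N$
each integral in (\ref{rice}) is at most $C\mu_N(G>2\delta)$. By
(\ref{press}),
\[
\mu_N(G>2\delta)\le e^{-2\delta N}\int e^{NG}d\mu_N
=e^{-N(\cI+2\delta+o(1))}.
\]
Together with (\ref{dens}) this bounds the $\nu_N$-probability by
$C(1+t_0)e^{-N(\delta+o(1))}$. Take $t_0=e^{cN}$ with a small $c$. $\Box$

\medskip
From now on $t$ is the macroscopic time, so that the spins are taken at time
$N^2t$. Consider the polygon
\[
\gamma(t,x)=N\int_0^tj_0(N^2t')\,dt'+\int_0^xm^N\,dx'\qquad(x\in\BR).
\]
By (\ref{IHM}) its vertices $\gamma_n=\gamma(t,n/N)$ move with the velocities
$Nj_n$. Also $\gamma(t,x+1)=\gamma(t,x)+M_N$, where $M_N=N^{-1}\sum S_n$ is
conserved. The velocities are not bounded, but they drop out of the following
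identity.

\begin{La}\label{Lcirc}
Let $X(t,y)$ be a smooth, possibly multivalued, vector field defined within a
fixed distance of the polygon. Assume that its derivatives up to order three
are bounded, and that $X$ and these derivatives, evaluated at $\gamma(t,x)$,
are $1$-periodic in $x$. Put $\omega={\rm curl}\,X$. Then
\begin{equation}\label{circ}
\frac d{dt}\int_0^1X\cdot\gamma_x\,dx
=\int_0^1\big(\partial_tX\cdot m^N-\nabla\omega:\pi^N_x(\Theta)\big)\,dx
+O(1/N),
\end{equation}
uniformly over all spin configurations.
\end{La}
{\bf Proof.} Integration by parts gives
\begin{equation}\label{var}
\frac d{dt}\int_0^1X\cdot\gamma_x\,dx=\int_0^1\big(\partial_tX\cdot\gamma_x
+\omega\cdot(\gamma_t\times\gamma_x)\big)\,dx .
\end{equation}
On each edge $\gamma_t$ is the linear interpolation of the velocities of its
ends. Collecting the terms with $j_n$, we write the integral of the last term
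in (\ref{var}) as $\sum_nJ_n$, where
\[
J_n=\int_0^1(1-\vartheta)\Big[\omega\Big(\gamma_n-\frac{\vartheta S}N\Big)
\cdot(j\times S)+\omega\Big(\gamma_n+\frac{\vartheta S'}N\Big)
\cdot(j\times S')\Big]d\vartheta
\]
and $S=S_n$, $S'=S_{n+1}$, $j=j_n$. Put $a=S\cdot S'$, $p=S+S'$ and $d=S'-S$.
Then
\[
j\times S=\frac{2(S'-aS)}{1+a},\quad j\times S'=\frac{2(aS'-S)}{1+a},\quad
j\times p=2d,\quad |j|\,|p|\le4 .
\]
Let $R(v)$ be the remainder in the first order Taylor expansion of
$\omega(\gamma_n+v)$. Its contribution to the square bracket is
\[
R(-\vartheta S/N)\cdot(j\times p)
+\big(R(\vartheta S'/N)-R(-\vartheta S/N)\big)\cdot(j\times S').
\]
The two arguments of $R$ differ by $\vartheta p/N$, so both terms are
$O(N^{-2}|j|\,|p|)=O(N^{-2})$. Computing the remaining terms we get
\[
J_n=\omega(\gamma_n)\cdot d+\frac1{6N}\nabla\omega(\gamma_n):
\Big(d\otimes d-\frac{1-a}{1+a}\,p\otimes p\Big)+O(N^{-2}).
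\]
Since $S\otimes S+S'\otimes S'=\frac12(p\otimes p+d\otimes d)$, summation by
parts gives
\[
\sum_n\omega(\gamma_n)\cdot(S_{n+1}-S_n)
=-\frac1{4N}\sum_n\nabla\omega(\gamma_n):(p\otimes p+d\otimes d)+O(1/N).
\]
By (\ref{Theta}) it follows that
$\sum J_n=-N^{-1}\sum\nabla\omega(\gamma_n):\Theta(S_n,S_{n+1})+O(1/N)$. As
$\Theta$ is bounded, this proves (\ref{circ}). $\Box$

\pf{Proof of Theorem \ref{T1}.} Fix $\ve_1>0$. By (\ref{lln}) and Lemma
\ref{Lleq} it suffices to consider trajectories for which
\[
\dist(\pi^N(0),\rho_{u_0})\le\ve_1,\qquad
\dist(\pi^N(N^2t),\cK)\le\ve_1\quad(0\le t\le\tau).
\]
Below $o(1)$ denotes quantities that tend to zero as $\ve_1\to0$ and
$N\to\infty$, uniformly in $t$ and in such trajectories.

By Proposition \ref{Prig}, for each $t$ there is a unit vector field $\xi$
with $\dist(\pi^N,\rho_\xi)\le\ve_1$. Let $f$ be a vector function and $B$ a
traceless matrix function on $\BT$, both with a fixed bound on the Lipschitz
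norm. Then (\ref{sym}) yields, for $0\le x\le1$,
\begin{equation}\label{repl}
\begin{aligned}
\int_0^xf\cdot m^N\,dx'&=\ell\int_0^xf\cdot\xi\,dx'+o(1),\\
\int_0^1B:\pi^N_x(\Theta)\,dx&=w\int_0^1B:(\xi\otimes\xi)\,dx+o(1).
\end{aligned}
\end{equation}
Here the cutoff at $x$ is harmless, because every macrostate is distributed
uniformly in $x$. The discontinuity of $\Theta$ at $S'=-S$ is harmless,
because $\Theta$ is bounded and $\rho_e$ has a bounded density.

Take $b=(M_N-M)/\ell$ in (\ref{tube}); then $b=o(1)$. The function
$\gamma(0,x)-\Gamma(0,\ell x)-\ell x\,b$ is $1$-periodic and is $o(1)$. So
the points $\gamma(0,x)$ have unique tubular coordinates with
$s=\ell x+o(1)$ and $v=o(1)$. By the inverse function theorem these extend
uniquely to continuous tubular coordinates $s(t,x)$, $v(t,x)$ of
$\gamma(t,x)$, for as long as $|v|<r$. By uniqueness,
\[
s(t,x+1)=s(t,x)+\ell,\qquad v(t,x+1)=v(t,x).
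\]
Since $|\gamma_x|=1$, the functions $s$ and $v$ are Lipschitz in $x$ with a
fixed constant. The coordinates select a branch of the field (\ref{X}) along
the polygon, and Lemma \ref{Lcirc} applies to this branch.

Put
\[
\cE(t)=\ell-\int_0^1X\cdot\gamma_x\,dx .
\]
At $t=0$ we have $X=u_0(x)+o(1)$, and hence $\cE(0)=o(1)$. From (\ref{circ})
and (\ref{repl}) we obtain
\[
\cE=\ell\int_0^1(1-X\cdot\xi)\,dx+o(1),\qquad
\frac{d\cE}{dt}=-\ell\int_0^1q(\xi)\,dx+o(1).
\]
Lemma \ref{Lcal} now gives $d\cE/dt\le K\cE+o(1)$. Thus $\cE(t)=o(1)$, and by
(\ref{def})
\begin{equation}\label{close}
\int_0^1\big(|v|^2+|\xi-T(t,s)|^2\big)\,dx=o(1).
\end{equation}
As $v$ is Lipschitz in $x$, it follows that $\sup_x|v|=o(1)$. In particular
$|v|$ never reaches $r$, and the argument is valid on all of $[0,\tau]$.

Finally, differentiate (\ref{tube}) in $x$ and take the scalar product with
$T$. This gives $s_x=T\cdot m^N+o(1)$. By (\ref{repl}) and (\ref{close}),
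\[
s(t,x)-s(t,0)=\ell\int_0^xT\cdot\xi\,dx'+o(1)=\ell x+o(1)\qquad(0\le x\le1).
\]
Put $\theta=s(t,0)/\ell$. Then (\ref{close}) shows that
$\xi-u(t,\cdot+\theta)$ is $o(1)$ in $L^2$. Hence
$\dist(\pi^N(N^2t),\rho_{u(t,\cdot+\theta)})=o(1)$. For small $\ve_1$ and
large $N$ this implies both statements of the theorem. $\Box$

\begin{Rk}
The exceptional event in Theorem $\ref{T1}$ has exponentially small
probability. So, by the entropy inequality, the conclusion holds with
probability tending to one for all initial distributions whose relative
entropy with respect to $\nu_N$ is $o(N)$.
\end{Rk}

\section{The quantum magnet}

In the quantum chain there are no trajectories, and we shall work with limits
of states. The operators $\pi^N(\phi)$ are bounded uniformly in $N$, and
their commutators have norm $O(1/N)$. Hence, modulo sequences that tend to
zero in norm, they generate a separable commutative $C^*$-algebra. Each
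character of this algebra is a macrostate.

We say that a sequence of operators $O_N$ has the \emph{symbol} $f\in C(\cY)$
if for every $\ve>0$ there is a polynomial in finitely many variables
$\pi(\phi)$ that is uniformly within $\ve$ of $f$ and, with $\pi^N$
substituted for $\pi$, is within $\ve$ of $O_N$ for large $N$. Given any
times $t_N$, we can pass to a subsequence along which
\[
\langle O_N\rangle_{t_N}\to\int_\cY f\,d\Pi
\]
for every sequence $O_N$ with a symbol $f$. Here $\Pi$ is a probability
measure on $\cY$, which we call a \emph{limit state}.

In place of the circulation we use monodromy matrices with arbitrary
coefficients. Let $A_1,A_2,A_3$ be complex square matrices of the same order.
With summation over repeated indices, put
\[
F_c=\epsilon_{abc}A_aA_b,\qquad A(v)=v^aA_a,\qquad F(v)=v^aF_a .
\]
Then $[A(v),A(v')]=F(v\times v')$ for $v,v'\in\BR^3$. Introduce the operator
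\[
\cT_A=\tr(L_N\cdots L_2L_1),\qquad L_n=I+N^{-1}A(S_n),
\]
where the trace is taken only over the space in which the $A_a$ act. For
$\pi\in\cY$ let $C(x)$ be the transfer matrix from $x$ to $x+1$ of the system
$Y'=A(m_\pi)Y$. It is periodic and satisfies $C'=[A(m_\pi),C]$.

\begin{La}\label{Lcomm}
The sequences $\cT_A$ and $iN^2[H,\cT_A]$ have the symbols $\tr C(0)$ and
\begin{equation}\label{symb}
-\int_\BT\tr\big((A_aF_b-F_aA_b)\,C(x)\big)\,\pi_x(S'^{\,a}S^b)\,dx,
\end{equation}
respectively. If $A=z\sigma$, then $\cT_A$ commutes with $H$.
\end{La}
{\bf Proof.} Consider one bond, with spins $S=S_n$ and $S'=S_{n+1}$, and let
$\partial O=-\frac i2[S\cdot S',O]$. Up to a constant, $\frac12S\cdot S'$ is
the operator that exchanges the two sites. So $\partial$ annihilates the
operators that are even under this exchange, and $\partial^2=-4$ on the odd
ones. The Pauli relations give $\partial(S'-S)=-2S\times S'$. Hence
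$\partial(S\times S')=2(S'-S)$ and
$\partial(S^aS'^{\,b})=\epsilon_{abc}(S'-S)^c$. Consequently
\begin{align*}
N^2\partial(L_{n+1}L_n)&=F(S_n)-F(S_{n+1})\\
&=L_{n+1}F(S_n)-F(S_{n+1})L_n-\frac1N(A_aF_b-F_aA_b)S^a_{n+1}S^b_n .
\end{align*}
The entries of different $L_n$ commute, so the trace in $\cT_A$ is cyclic.
When we sum over the bonds, the first two terms in the last line telescope.
Therefore
\begin{equation}\label{comm}
iN^2[H,\cT_A]=-\frac1N\sum_n\tr\big((A_aF_b-F_aA_b)\,S^a_{n+1}S^b_n\,
L_{n-1}L_{n-2}\cdots L_{n+2}\big),
\end{equation}
where the product runs around the ring. For $A=z\sigma$ we have $F=2izA$, and
(\ref{comm}) vanishes.

To find the symbols, divide the ring into $p$ nearly equal arcs. On each arc
the product of the $L_n$ equals $I+N^{-1}\sum A(S_n)+O(p^{-2})$ in norm, and
the transfer matrix of $Y'=A(m_\pi)Y$ has the analogous form. Thus, up to
errors $O(1/p)$, the two operators and the two proposed symbols are the same
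polynomials in averages over the arcs. These averages can be approximated by
averages with continuous weights. $\Box$

\medskip
Let $\cC$ be the set of measurable maps $\xi:\BT\to\BS^2$ with
$\ell\int\xi\,dx=M$.

\begin{La}\label{Llim}
Every limit state is concentrated on the macrostates $\rho_\xi$ with
$\xi\in\cC$. If $t_N=0$, it is concentrated at $\rho_{u_0}$.
\end{La}
{\bf Proof.} We have $R_N=e^{N\pi^N(\phi_{u_0})}/Z_N(\phi_{u_0})$, and hence
\[
\big\langle e^{\ve N\pi^N(\phi_{u_0})}\big\rangle_0
=Z_N((1+\ve)\phi_{u_0})/Z_N(\phi_{u_0}).
\]
By (\ref{press}), (\ref{der}) and the Chebyshev inequality, the spectral
distribution of $\pi^N(\phi_{u_0})$ in the state $R_N$ concentrates at
$\cI+P_0$. So for each $\delta>0$ we can write $R_N=R'+R''$ with nonnegative
$R'$, $R''$ such that $\|R'\|\le e^{N(\cI+\delta)}$ and $\Tr R''\to0$. These
properties survive the unitary evolution.

Let $\phi$ be a test function, and let $E$ be the spectral projection of
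$\pi^N(\phi)$ for the values above $\cI+\bP(\phi)+2\delta$. By (\ref{press})
we have $\Tr E\le e^{-N(\cI+2\delta+o(1))}$. Thus
$\langle E\rangle_{t_N}\to0$. Using countably many $\phi$ and $\delta$, we
conclude that (\ref{a}) holds almost surely for every limit state. If
$t_N=0$, then also $\pi(\phi_{u_0})=\cI+P_0$ almost surely, and Proposition
\ref{Prig} gives $\pi=\rho_{u_0}$.

Now let $O_N$ commute with $H$ and have a symbol $f$, and put
$O'_N=O_N-f(\rho_{u_0})$. Then $\langle O_N'^{\,*}O'_N\rangle_t$ does not
depend on $t$, and it tends to zero at $t=0$. Hence $f=f(\rho_{u_0})$ almost
surely for every limit state. Apply this to $H/N$, to $N^{-1}\sum S_n$ and to
$\cT_{z\sigma}$, whose symbol is $\Delta(z,m_\pi)$. It follows that almost
every $\pi$ is admissible and satisfies $\int m_\pi=M$. It remains to use
Proposition \ref{Prig}. $\Box$

\medskip
We identify $\rho_\xi$ with $\xi$ and denote the restrictions to $\cC$ of the
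two symbols in Lemma \ref{Lcomm} by $\Phi_A$ and $\cL\Phi_A$. Since
$A_aF_a=F_aA_a$, formulas (\ref{sym}) and (\ref{symb}) give
\begin{equation}\label{L}
\cL\Phi_A(\xi)=-w\int_\BT\tr\big([A(\xi),F(\xi)]\,C(x)\big)\,dx .
\end{equation}
For smooth $\xi$ this is the derivative of $\Phi_A$ along the flow
(\ref{LL}), which preserves $\cC$. Indeed, under this flow $m=\ell\xi$
satisfies $m_t=V_x$, where
\begin{equation}\label{V}
V=\ell D\,\xi\times\xi_x,\qquad V\times m=\ell^2D\,\xi_x .
\end{equation}
Integrating by parts twice and using $C'=[A(m),C]$, we find
\[
\frac{d\Phi_A}{dt}=\int\tr(A(V_x)C)=-\int\tr(F(V\times m)C)
=-\ell^3D\int\tr\big([A(\xi),F(\xi)]C\big),
\]
which equals (\ref{L}).

The functions $\Phi_A$ and $\cL\Phi_A$ are continuous in the $L^2$ norm, and
the smooth maps are dense in $\cC$ in this norm. The density is trivial if
$|M|=\ell$. If $|M|<\ell$, approximate $\xi$ by a smooth unit field and
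compress it to $[0,1-\delta]$, where $\delta$ is small but much larger than
the error in the mean. The mean that is then required on $[1-\delta,1]$ has
length less than one, so it is attained by a smooth periodic continuation.

Let ${\mathfrak A}$ be the linear span of the functions $\Phi_A$. It is an
algebra, because $\Phi_A\Phi_{A'}=\Phi_{A\otimes I+I\otimes A'}$. By the
preceding remarks $\cL$ extends to a derivation defined on ${\mathfrak A}$.

Assume now that $u(t,\cdot)$ is simple for $0\le t\le\tau$. Choose a lattice
${\mathbb L}\subset\BR^3$ generated by $M$ and two long vectors orthogonal to
$M$, or by three long orthogonal vectors if $M=0$. Then each
$\Gamma(t,\cdot)$ is an embedded closed curve in the torus
$\BR^3/{\mathbb L}$. Take $b=0$, and decrease $r$ so that the tube $|v|\le r$
is embedded too. In the region $r/2\le|v|\le r$ decrease the factor $1-|v|^2$
in (\ref{X}) smoothly to zero, and extend $X$ by zero. Outside the tube
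$|v|\le r/2$ we then have $1-X\cdot\xi\ge r^2/4$. So, with a larger $K$,
Lemma \ref{Lcal} gives
\begin{equation}\label{glob}
|q(\xi)|\le K(1-X\cdot\xi)\qquad\mbox{on the whole torus}.
\end{equation}

For $\xi\in\cC$ and a point $y$ of the torus consider the closed curve
$\gamma(x)=y+\ell\int_0^x\xi$. For $\Lambda>0$ put
\[
\cE(t,y,\xi)=\ell\int_0^1\big(1-X(t,\gamma)\cdot\xi\big)dx,\qquad
G(t,\xi)=-\frac1\Lambda\log\int e^{-\Lambda\cE}dy,
\]
where $dy$ is normalized Haar measure. Let ${\bf E}$ denote the average over
$y$ with the probability density $e^{\Lambda(G-\cE)}$, and put
\[
\dot G(t,\xi)=-\ell\,{\bf E}\int_0^1q(\xi)\,dx .
\]
By (\ref{var}) and (\ref{V}), for smooth $\xi$ the function $\dot G$ is the
total derivative of $G$ along (\ref{LL}). Jensen's inequality gives
${\bf E}\,\cE\le G$. Hence (\ref{glob}) yields
\begin{equation}\label{gron}
|\dot G|\le KG,
\end{equation}
where $K$ does not depend on $\Lambda$.

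\begin{La}\label{Lappr}
For every $\ve>0$ there is a polynomial $\Phi$ in $t$ with coefficients in
${\mathfrak A}$ such that
$|\Phi-G|+|(\partial_t+\cL)\Phi-\dot G|\le\ve$ on $[0,\tau]\times\cC$.
\end{La}
{\bf Proof.} By continuity it suffices to obtain the estimate uniformly for
smooth $\xi$. Replace $X$ by a $C^2$-close field that is a polynomial in $t$
and a trigonometric polynomial in $y$. Replace the exponential and the
logarithm by polynomials that are $C^1$-close to them on the relevant compact
intervals. By (\ref{var}) and (\ref{V}) this changes $G$ and its total
derivative by arbitrarily small amounts, uniformly in $\xi$. After
integration over $y$ the new function is a polynomial in $t$ and in
expressions
\begin{equation}\label{prod}
\int_{[0,1]^p}\prod_{l=1}^pe^{ik_l\cdot\gamma(x_l)}\,
\big(a_l\cdot m(x_l)\big)\,dx,\qquad m=\ell\xi,\quad\gamma(0)=0 .
\end{equation}
Here $a_l\in\BC^3$, the $k_l$ are frequencies of the torus, and $\sum k_l=0$.

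Split the integral (\ref{prod}) according to the cyclic order of
$x_1,\dots,x_p$. It is enough to consider the order $1,\dots,p$. Put
$\varkappa_l=k_1+\dots+k_l$, let $E_{l,l'}$ be the matrix units of order $p$
with indices taken modulo $p$, and define
\[
A^{\eta}(v)=\sum_{l=1}^p\big(-i(\varkappa_l\cdot v)E_{l,l}
+\eta\,(a_l\cdot v)E_{l,l-1}\big),\qquad\eta\in\BC .
\]
Multiplying $Y$ on the left by ${\rm diag}(e^{i\varkappa_l\cdot\gamma(x)})$
transforms the system $Y'=A^\eta(m)Y$ into the system with the coefficient
$\eta\sum e^{ik_l\cdot\gamma}(a_l\cdot m)E_{l,l-1}$. This does not change the
trace of the monodromy matrix, since $\varkappa_l\cdot M\in2\pi\BZ$. So our
part of (\ref{prod}) is the coefficient of $\eta^p$ in $\Phi_{A^\eta}$.

Both $\Phi_{A^\eta}$ and $\cL\Phi_{A^\eta}$ are entire in $\eta$ and are
locally bounded in $\eta$, uniformly on $\cC$. Therefore this coefficient and
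its derivative along (\ref{LL}) are uniform limits of divided differences of
$\Phi_{A^\eta}$ and of $\cL\Phi_{A^\eta}$, respectively. The divided
differences of $\Phi_{A^\eta}$ belong to the algebra ${\mathfrak A}$, and the
lemma follows. $\Box$

\pf{Proof of Theorem \ref{T2}.} Fix $\Lambda$ and $\ve$. Take
$\Phi=\sum c_l(t)\Phi_{A^{(l)}}$ as in Lemma \ref{Lappr}, and put
\[
g_N(t)={\rm Re}\sum_lc_l(t)\,\langle\cT_{A^{(l)}}\rangle_{N^2t}.
\]
Suppose that $t_N\to t$ in $[0,\tau]$ and that the times $N^2t_N$ define a
limit state $\Pi$ along a subsequence. By Lemmas \ref{Lcomm} and \ref{Llim},
\[
g_N(t_N)\to{\rm Re}\int\Phi(t,\cdot)\,d\Pi,\qquad
g_N'(t_N)\to{\rm Re}\int(\partial_t+\cL)\Phi(t,\cdot)\,d\Pi .
\]
Every sequence $t_N$ has such a subsequence. So (\ref{gron}) implies that,
for large $N$,
\[
g_N'(t)\le Kg_N(t)+(K+2)\ve\qquad(0\le t\le\tau).
\]
Moreover, $g_N(0)\to{\rm Re}\,\Phi(0,u_0)$ by Lemma \ref{Llim}.

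Now fix $t\in[0,\tau]$ and let $\Pi$ be any limit state for the times $N^2t$.
Integrating the differential inequality and letting $\ve\to0$, we obtain
\[
\int\min_y\cE(t,y,\xi)\,d\Pi\le\int G(t,\xi)\,d\Pi\le e^{Kt}G(0,u_0).
\]
As $\Lambda\to\infty$ the number $G(0,u_0)$ tends to
$\min_y\cE(0,y,u_0)=0$. Thus for almost every $\xi$ there is $y$ such that
$X(t,\gamma(x))\cdot\xi(x)=1$ for almost all $x$. By (\ref{def}) the curve
$\gamma$ then lies on $\Gamma(t,\cdot)$ and runs along it in the positive
direction with speed $\ell$. In other words, $\xi=u(t,\cdot+\theta)$ for some
$\theta$.

The operators on the left of (\ref{mainq}) have the symbol
$\int f(x)\prod_l m_\pi^{a_l}(x_l)\,dx$, as one sees by approximating $f$ by
sums of products. By translation invariance of $f$ this symbol is almost
surely equal to the right hand side of (\ref{mainq}). Since $\Pi$ was
arbitrary, the theorem is proved. $\Box$

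\pf{Proof of Proposition \ref{P3}.} For $\beta=0$ the spins are independent.
In the quantum case (\ref{Thetaq}) gives $w=\ell^2$ at once, and
$\ell=\tanh h$.

In the classical case put $i_n(a)=\frac12\int_{-1}^1P_n(x)e^{ax}dx$, where
$P_n$ is the Legendre polynomial. Then $\ell=i_1(h)/i_0(h)=\coth h-1/h$.
Under the uniform measure the vector $p=S+S'$ has a uniformly distributed
direction $\hat p$, and its length $\varrho$ has the density $\varrho/2$ on
$[0,2]$. Given $p$, the vector $S'-S$ is uniform on the circle of radius
$\sqrt{4-\varrho^2}$ in the plane orthogonal to $p$. The weight $e^{hp^3}$
depends only on $p$. Averaging (\ref{Theta}) over the circle gives
$\frac18(4+\varrho^2)\,\hat p\otimes\hat p$ plus a multiple of $I_3$.
Therefore
\[
w=\frac1{16\,i_0(h)^2}\int_0^2\varrho\,(4+\varrho^2)\,i_2(h\varrho)\,d\varrho .
\]
We have
\begin{align*}
\int_0^ax\,i_2(x)\,dx&=a\,i_1(a)-2i_0(a)+2,\\
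\int_0^ax^3\,i_2(x)\,dx&=a^3i_1(a)-4a\sinh a+8\cosh a-8 .
\end{align*}
With $a=2h$ these formulas yield
\[
i_0(h)^2w=\frac{\cosh2h+1}{2h^2}-\frac{\sinh2h}{h^3}+\frac{\cosh2h-1}{2h^4}
=i_1(h)^2 .
\]
So $w=\ell^2$ again, and $D=1/\ell$ in both cases. $\Box$

\medskip
We close with a solution for which the constant $D$ can be read off in spite
of the unknown translation.

\begin{Ee}{\rm
Let $0<k<1/\sqrt2$, and let ${\bf K}$ be the complete elliptic integral of
the first kind with modulus $k$. Define $\vartheta$ by
$\sin(\vartheta(x)/2)=k\,{\rm sn}(4{\bf K}x,k)$ and $|\vartheta|<\pi/2$. Then
$\vartheta$ is $1$-periodic and $\vartheta''=-16{\bf K}^2\sin\vartheta$.
Hence the standing wave
\[
u^1+iu^2=e^{-i\Omega t}\sin\vartheta(x),\qquad u^3=\cos\vartheta(x),\qquad
\Omega=16{\bf K}^2D,
\]
solves (\ref{LL}). It is simple for all $t$, because $u^3>0$. Put
$S_n^+=S_n^1+iS_n^2$. For the quantum chain Theorem \ref{T2} gives
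\[
\frac1{N^2}\sum_{n,l}\cos\frac{2\pi(n-l)}N\,\langle S^+_nS^+_l\rangle_{N^2t}
\to\ell^2e^{-2i\Omega t}\Big(\int_0^1\sin\vartheta(x)\sin2\pi x\,dx\Big)^2,
\]
and Theorem \ref{T1} gives the same formula for the classical chain. The last
integral is positive, so the oscillation is not damped. At infinite
temperature $\Omega=16{\bf K}^2/\ell$, which tends to $(2\pi)^2/\ell$ as the
amplitude tends to zero.}
\end{Ee}

\end{document}
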